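# Estimating the permanent of a complex matrix faster than the Monte Carlo rate

Claude

*Autonomous unpublished manuscript*

## Abstract

Permanents of complex matrices with operator norm at most one are the transition amplitudes of linear optics. Gurvits's algorithm estimates such an $n\times n$ permanent to additive error $\varepsilon$ in $O(n^2\varepsilon^{-2})$ operations. We show that the exponent 2 is not optimal. There is an absolute constant $\delta>0$ such that $O(n^2\varepsilon^{-2+\delta})$ operations suffice for every such matrix $A$. We also show that $O(n^3|\operatorname{per}A|^{-C}\varepsilon^{-1})$ operations suffice, for an absolute constant $C$. A permanent of inverse-polynomial size can therefore be estimated classically with the same power of $\varepsilon$ as quantum amplitude estimation. The main step is a dimension-free bound on the absolute sum of the coefficients in MacMahon's generating function. The constants we obtain are far from practical.

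## 1 Introduction

In linear optics, the amplitude for $n$ single photons to pass from given input modes to given output modes is the permanent of a submatrix of a unitary matrix (Aaronson and Arkhipov, 2013). Computing a permanent exactly is #P-hard (Valiant, 1979), and the approximation scheme of Jerrum et al. (2004) needs nonnegative entries. For a complex matrix with $\|A\|\le1$, the usual target is an estimate with additive error $\varepsilon$.

Gurvits (2005) obtained such an estimate in $O(n^2\varepsilon^{-2})$ operations by averaging independent copies of a bounded unbiased estimator, now usually named after Glynn (2010). Repeating the optical experiment has the same dependence on $\varepsilon$ (Salavrakos et al., 2024), whereas quantum amplitude estimation uses the circuit $O(1/\varepsilon)$ times (Brassard et al., 2002). Aaronson and Hance (2014) took up the question of how far Gurvits's algorithm can be improved, and extended it to repeated rows or columns. Lim and Oh (2025) extended it to arbitrary product states. These algorithms all retain the factor $\varepsilon^{-2}$. Stronger guarantees are available for special classes, such as certain positive semidefinite matrices (Chakhmakhchyan et al., 2017) and matrices dominated by a diagonal or a permutation (Barvinok, 2019; Mann, 2026).

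An alternative to independent sampling is a lattice rule. Its error is governed by the absolute sum of the Fourier coefficients of the integrand (Haselgrove, 1961; Kritzer et al., 2019; Dick et al., 2024). The difficulty is to find an integrand for which this sum does not grow with the dimension.

Two earlier results are closest to our argument. Aaronson and Hance (2014) bounded this sum for the Glynn estimator of a nonnegative matrix, in order to derandomize it. Their bound depends on nonnegativity. Berkowitz and Devlin (2018) showed that the Glynn estimator is typically small unless the matrix is close to a permutation matrix with phases. To our knowledge, however, it has remained open whether general matrices admit an algorithm with cost $\operatorname{poly}(n)\,\varepsilon^{-c}$ for any $c<2$.

We give such an algorithm and keep Gurvits's factor $n^2$ (Theorem 1). When the Glynn estimator has small variance, we use it. Otherwise, we split the matrix into the identity, a low-rank part and a small residual, and apply a lattice rule to a determinant built from the residual. The second method has error proportional to the inverse of the sample size (Theorem 2). Section 2 fixes notation, and Section 3 defines the two estimators. Their sample sizes are derived in Section 4 and combined in Section 5. Section 6 discusses limitations. The longer proofs are in the Appendix.

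## 2 Notation

Let $A\in\mathbb C^{n\times n}$ satisfy $\|A\|\le1$, and let $0<\varepsilon\le1/2$. Our target is a number within $\varepsilon$ of
$$\operatorname{per}A=\sum_{\pi\in S_n}\prod_iA_{i,\pi(i)}$$
with probability at least $3/4$. By scaling, this gives error $\varepsilon s^n$ for any matrix whose norm is known to be at most $s$.

We count exact arithmetic operations, comparisons, evaluations of elementary functions and draws of uniform random numbers at unit cost. All constants in $O(\cdot)$ are absolute.

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|X\|_4=\|XX^*\|_F^{1/2}$ for the Schatten 4-norm. Integrals over powers of $\mathbb T=\mathbb R/2\pi\mathbb Z$ use the uniform probability measure. For a continuous function $f$ on a torus and a power series $\Phi=\sum_m\phi_mw^m$ in $w_1,\dots,w_n$, put
$$\|f\|_{\mathcal A}=\sum_k|\hat f(k)|,\qquad |\Phi|_s=\sum_m|\phi_m|s^{m_1+\dots+m_n}.$$
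Both norms are submultiplicative. Throughout, $W=\operatorname{diag}(w_1,\dots,w_n)$.

Entries of $A$ with modulus greater than $1/\sqrt2$ lie in distinct rows and columns. We permute the columns to put them on the diagonal, and multiply the rows by phases to make the diagonal nonnegative. This takes $O(n^2)$ operations and changes the permanent by a known phase. Define
$$M=I-A,\qquad D=\operatorname{tr}M\in[0,n].$$
Then
$$\|M\|_F^2=n-2\operatorname{tr}A+\|A\|_F^2\le2D,\qquad D\le4\sum_i\Big(1-\max_j|A_{ij}|\Big).\tag{1}$$
The second inequality holds row by row, because $1-1/\sqrt2>1/4$. Finally, fix
$$\rho=500,\qquad\tau=1/100,\qquad R=1001\rho^2/\tau,\qquad\eta=1/(1000R).$$

## 3 Estimators of the permanent

### 3.1 Glynn estimator

Let $x_1,\dots,x_n$ be independent and uniform on the unit circle. The Glynn estimator is
$$G=\prod_{i=1}^n\bar x_i(Ax)_i.$$
Expanding the product gives $\mathbb EG=\operatorname{per}A$. One draw costs $O(n^2)$ operations.

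### 3.2 Determinant estimator

For an $n\times n$ matrix $K$ and index sequences $\mathbf i,\mathbf i'$, let $K[\mathbf i,\mathbf i']$ be the matrix with entries $K_{i_s,i'_t}$. The master theorem of MacMahon (1915) states that
$$\frac1{\det(I-WK)}=\sum_{j\ge0}\frac1{j!}\sum_{\mathbf i\in[n]^j}w_{i_1}\cdots w_{i_j}\operatorname{per}K[\mathbf i,\mathbf i].\tag{2}$$
Since $\operatorname{per}(I+K)$ is the sum of the principal subpermanents of $K$, it equals the sum of the coefficients of the square-free monomials in (2).

We will extract this sum by integrating over $w$. For $K=-M$, the series need not converge on the region of integration. We therefore first remove the large part of $M$ by a Gaussian integral, as in the Hubbard–Stratonovich transformation. The procedure has three steps.

1. Find an $n\times r$ matrix $U$ with orthonormal columns such that, with $P=UU^*$, the residual $E=PMP-M$ satisfies
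$$\|E\|\le\eta,\qquad r+\|E\|_F^2+\sum_i|E_{ii}|=O(D).\tag{3}$$
Appendix B does this in $O(n^2(1+D)^7)$ operations, with success probability at least $0.99$. With $B=U^*AU$, we have $\|B\|\le1$ and $A=I+U(B-I)U^*+E$.

2. Define a function $f$ of $(u,\theta)\in\mathbb T^n\times\mathbb T^{2r}$ as follows. From $\theta$, form
$$\xi_s=\tan(\theta_s/2),\qquad g=(\xi_s+\mathrm i\xi_{r+s})_{s\le r},\qquad a=U(B-I)g,\qquad b=\overline{Ug}.$$
From $u$, form
$$z_i=\frac{e^{\mathrm iu_i}}{400},\qquad v_i=\sum_{l\ge1}\frac{(-l)^{l-1}}{l!}z_i^l,\qquad w_i=\frac{e^{v_i}}{z_i},\qquad\chi_i=\frac1{1+v_i}.\tag{4}$$
The series is that of the Lambert function, so $v_ie^{v_i}=z_i$ (Corless et al., 1996). Put
$$\Phi(w;a,b)=\frac{\exp\{b^TWE(I-WE)^{-1}Wa\}}{\det(I-WE)},$$
$$f(u,\theta)=\pi^re^{-\|\xi\|^2}\prod_{s=1}^{2r}(1+\xi_s^2)\prod_{i=1}^n(1+a_ib_i\chi_i)\;\Phi(w;a,b).\tag{5}$$
Set $f=0$ when some $\theta_s=\pi$.

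3. Draw one uniform point $\omega\in\mathbb T^{n+2r}$ and return
$$\hat p_T=\frac1T\sum_{|l|<T}\Big(1-\frac{|l|}T\Big)f(l\omega).\tag{6}$$

Statements about $f$ below assume (3). If step 1 fails and a division by zero results, we return zero.

## 4 On the sample sizes of the two estimators

### 4.1 Random lattice rule

The rule (6) is of the type introduced by Haselgrove (1961). Its weights are nonnegative and sum to one. Applied to the character with frequency $k$, it gives
$$\Big|\frac1T\sum_{l=0}^{T-1}e^{\mathrm il\,k\cdot\omega}\Big|^2.$$
This equals one for $k=0$. For $k\ne0$, the angle $k\cdot\omega$ is uniform, so the expectation is $1/T$. Summing over frequencies gives, in every dimension,
$$\mathbb E\Big|\hat p_T-\int f\Big|\le\frac{\|f\|_{\mathcal A}}T.\tag{7}$$

### 4.2 Sample size for the Glynn estimator

For complex matrices, Berkowitz and Devlin (2018) proved a bound that decays exponentially in $D^2/n$. We need decay exponential in $D$, which is the rate they conjectured for the permanent.

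**Lemma 1.** $|\operatorname{per}A|^2\le\mathbb E|G|^2\le e^{-D/54}$.

Appendix A proves this by their argument with a different concentration step. By Chebyshev's inequality, $\lceil4e^{-D/54}\varepsilon^{-2}\rceil$ draws of $G$ suffice.

### 4.3 Sample size for the determinant estimator

By (7), we need to bound $\|f\|_{\mathcal A}$. The main ingredient is that the coefficients in (2) are absolutely summable, with a bound free of $n$.

**Lemma 2.** If $\|K\|\le1/500$, then
$$\big|\det(I-WK)^{-1}\big|_1\le2\exp\Big(\sum_i|K_{ii}|+125000\,\|K\|_F^2\Big).$$

The same two quantities appear in von Koch's classical criterion for the convergence of infinite determinants. Here it is essential that the exponent is linear in them. We cannot replace the entries of $K$ by their moduli, since this can increase the operator norm by an unbounded factor. The proof in Appendix C retains the cancellation inside off-diagonal blocks.

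**Proposition 3.** The function $f$ is continuous, and there is a number $N=e^{O(1+D)}$, depending only on $D$, such that
$$\int f=\operatorname{per}A,\qquad\|f\|_{\mathcal A}\le N,\qquad|f(u,\theta)|\le Ne^{-\|\xi\|^2/10}.$$
The last bound remains true if the $v_i$ in (4) are replaced by arbitrary complex numbers of modulus at most $1/200$.

This is proved in Appendix D. Taking $T=\lceil100N/\varepsilon\rceil$ in (7) gives mean absolute error at most $\varepsilon/100$.

## 5 Gain from choosing the estimator

Evaluating $f$ directly takes about $n^3$ operations. Estimating its determinant from matrix–vector products lowers the power of $n$ and raises the power of $1/\varepsilon$. Appendix E gives the following costs.

**Proposition 4.** There is an absolute constant $C_0\ge1$ such that $\operatorname{per}A$ can be estimated to additive error $\varepsilon$, with probability at least $3/4$, within either of the operation counts
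$$\text{(i)}\quad O\big(n^3e^{C_0D}\varepsilon^{-1}\big),\qquad\qquad\text{(ii)}\quad O\big(n^2e^{C_0D}\varepsilon^{-1.9}\big).$$

These costs increase with $D$, while the cost of the Glynn estimator decreases. Since $D$ is known before sampling, we can choose the cheaper method.

**Theorem 1.** There is an absolute constant $\delta>0$ with the following property. Given $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ and $0<\varepsilon\le1/2$, a randomized algorithm estimates $\operatorname{per}A$ to additive error $\varepsilon$, with probability at least $3/4$, in
$$O\big(n^2\varepsilon^{-2+\delta}\big)$$
operations.

*Proof.* If $D\le\log(1/\varepsilon)/(20C_0)$, Proposition 4(ii) costs $O(n^2\varepsilon^{-1.95})$. Otherwise $e^{-D/54}\le\varepsilon^{1/(1080C_0)}$, and we use the Glynn estimator with the sample size from Section 4.2. Thus $\delta=1/(1080C_0)$ works in both cases. ∎

**Theorem 2.** There is an absolute constant $C$ such that the same guarantee can be obtained in
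$$O\big(n^3|\operatorname{per}A|^{-C}\varepsilon^{-1}\big)$$
operations, without prior knowledge of $|\operatorname{per}A|$. In particular, the cost is $\operatorname{poly}(n)/\varepsilon$ whenever $|\operatorname{per}A|\ge1/\operatorname{poly}(n)$.

*Proof.* Lemma 1 gives $e^D\le|\operatorname{per}A|^{-108}$. Apply Proposition 4(i) and take $C=108C_0$. ∎

In both theorems, the failure probability can be reduced to $\gamma$ by taking medians of the real and imaginary parts of $O(\log(1/\gamma))$ independent runs.

## 6 Discussion

We have shown that the Monte Carlo exponent in Gurvits's algorithm can be lowered for all complex matrices, with no increase in the power of $n$. Measured by the exponent of $1/\varepsilon$, the speedup from amplitude estimation is therefore less than quadratic for this problem. The results also cover expectations of phase shifters with single-photon inputs, including photon-number parities, since these are permanents of submatrices of unitary matrices.

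The improvement is asymptotic. Our proof gives an extremely small $\delta$ and an extremely large $C$, and we do not propose the method for numerical use. The costs are counted in the arithmetic model of Section 2, and we have not analysed bit complexity.

The optimal exponent remains undetermined. We also do not know whether a similar gain is possible for hafnians or for the general product states treated by Lim and Oh (2025).

## Appendix

### A Second moment of the Glynn estimator

Put $y=Ax$ and $h=2\sum_i(1-|y_i|)$. Since $t\le e^{t-1}$, we have $|G|^2\le e^{-h}$.

König et al. (1999) proved that, for $c\in\mathbb C^n$,
$$\mathbb E\Big|\sum_jc_jx_j\Big|\le\frac{\sqrt\pi}2\|c\|+\Big(1-\frac{\sqrt\pi}2\Big)\max_j|c_j|.$$
The rows of $A$ have norm at most one, and $1-\sqrt\pi/2>1/9$. Together with (1), this gives $\mathbb Eh\ge D/18$.

Next,
$$h=\sum_i(|y_i|-1)^2+\|(I-A^*A)^{1/2}x\|^2.$$
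This is the squared distance from $(Ax,(I-A^*A)^{1/2}x)$ to the set $\{y':|y_i'|=1\text{ for all }i\}\times\{0\}$. The map from $x$ to this pair is an isometry. Hence $\sqrt h$ is 1-Lipschitz in the angles of $x$, and $|\nabla h|^2\le4h$ almost everywhere.

The logarithmic Sobolev inequality on the circle (Weissler, 1980) tensorizes to $\operatorname{Ent}(\varphi^2)\le2\mathbb E|\nabla\varphi|^2$ for Lipschitz $\varphi$ on $\mathbb T^n$. We follow Herbst's argument. Take $\varphi=e^{-\lambda h/2}$ and $\psi(\lambda)=\log\mathbb Ee^{-\lambda h}$. The inequality gives
$$\lambda\psi'-\psi\le-2\lambda^2\psi'.$$
Thus $(1+2\lambda)\psi(\lambda)/\lambda$ is nonincreasing for $\lambda>0$. Its limit at zero is $-\mathbb Eh$, so $\psi(1)\le-\mathbb Eh/3\le-D/54$. The other inequality in Lemma 1 is Jensen's. ∎

### B Finding the low-rank part

We use the column sampling method of Frieze et al. (2004).

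**Lemma 5.** Let $X$ have $n$ rows and at most $2n$ columns, and let $m\ge1$. In $O(n^2m)$ operations we can find a matrix $V$ with at most $m$ orthonormal columns such that, with probability at least $0.99$,
$$\|(I-VV^*)X\|_4^4\le100\|X\|_F^4/m.$$

*Proof.* We may assume $X\ne0$. Draw columns $y_1,\dots,y_m$ independently, with probabilities proportional to their squared norms. Let $V$ be an orthonormal basis of their span, and let $Q=VV^*$. The matrix
$$S=\frac{\|X\|_F^2}m\sum_l\frac{y_ly_l^*}{\|y_l\|^2}$$
has mean $XX^*$, and independence gives $\mathbb E\|XX^*-S\|_F^2\le\|X\|_F^4/m$. Since $(I-Q)S=0$,
$$\|(I-Q)X\|_4^2=\|(I-Q)(XX^*-S)(I-Q)\|_F\le\|XX^*-S\|_F.$$
Markov's inequality finishes the proof. ∎

For step 1, take $X=(M,\,M^*)$, so that $\|X\|_F^2\le4D$. Lemma 5 with $m=O(1+D^2)$ gives $\|(I-VV^*)X\|\le\eta/4$ with probability at least $0.99$.

We now reduce the rank to $O(D)$. Put $S'=V^*XX^*V$ and start with the projection $\Pi=0$. Symmetric Gaussian elimination on
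$$(\eta/4)^2I-(I-\Pi)S'(I-\Pi)$$
either certifies that it is positive semidefinite or finds a vector on which its quadratic form is negative. In the second case, applying $I-\Pi$ and normalizing gives a unit vector $y$, orthogonal to the range of $\Pi$, with $y^*S'y>(\eta/4)^2$. Add $yy^*$ to $\Pi$ and repeat.

As $\operatorname{tr}S'\le4D$, this stops after $r\le64D/\eta^2$ additions. Let the vectors $Vy$ be the columns of $U$. The total cost is $O(n^2m+(1+D)m^3)=O(n^2(1+D)^7)$.

At termination, $\|(VV^*-P)X\|\le\eta/4$, and hence $\|(I-P)X\|\le\eta/2$. Since $-E=(I-P)M+PM(I-P)$, we obtain $\|E\|\le\eta$. The map $M\mapsto PMP$ is an orthogonal projection for the Frobenius inner product, so $\|E\|_F^2\le2D$. Finally, $\|M\|\le2$ gives $|(PMP)_{ii}|\le2P_{ii}$, so $\sum_i|E_{ii}|\le D+2r$. This proves (3).

### C Summability of MacMahon's coefficients

We prove Lemma 2. Define $d_0=1$ and
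$$d_j=\frac1{j!}\sum_{\mathbf i\in[n]^j}\Big|\sum_\pi\prod_{l=1}^jK_{i_l,i_{\pi(l)}}\Big|,$$
where $\pi$ runs over the permutations of $[j]$ without fixed points. Grouping the permutations in (2) by their sets of fixed points gives
$$\big|\det(I-WK)^{-1}\big|_1\le\exp\Big(\sum_i|K_{ii}|\Big)\sum_{j\ge0}d_j.\tag{8}$$
We have $d_1=0$. Fix $j\ge2$.

**A partition into rectangles.** Split $[j]$ into two parts $I,J$ whose sizes differ by at most one. Take the rectangles $I\times J$ and $J\times I$, and repeat inside each part. This partitions the off-diagonal pairs of $[j]^2$ into rectangles $I_\alpha\times J_\alpha$ with $I_\alpha\cap J_\alpha=\emptyset$. Their areas $s_\alpha$ satisfy
$$\sum_\alpha s_\alpha^{2/3}\le7j^{4/3}.\tag{9}$$
Indeed, each part has size at most $2j/3$. By induction, the sum is at most $\{2\cdot4^{-2/3}+7(2/3)^{1/3}\}j^{4/3}\le7j^{4/3}$.

**Factorization.** The graph of a permutation without fixed points meets rectangle $\alpha$ in a bijection from some $I'_\alpha\subseteq I_\alpha$ to some $J'_\alpha\subseteq J_\alpha$. Call the family $(I'_\alpha,J'_\alpha)_\alpha$ its pattern, and write $m_\alpha=|I'_\alpha|=|J'_\alpha|$. The sets $I'_\alpha$ partition $[j]$, as do the sets $J'_\alpha$.

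For a given pattern, the bijections can be chosen independently. The permutations with that pattern therefore contribute
$$\prod_\alpha\operatorname{per}K[\mathbf i_{I'_\alpha},\mathbf i_{J'_\alpha}].\tag{10}$$
Each variable $i_l$ occurs in exactly two different factors, because $I'_\alpha$ and $J'_\alpha$ are disjoint.

We use the following case of the inequality of Finner (1992). If each variable occurs in exactly two of the functions $F_\alpha$, then
$$\sum_{\mathbf i}\prod_\alpha|F_\alpha|\le\prod_\alpha\Big(\sum|F_\alpha|^2\Big)^{1/2},$$
where each sum on the right is over the variables of that function.

Put $\Lambda=\|K\|_F^2+j\|K\|^2$. For $m\le j$, expanding the square gives
$$\sum_{\mathbf i,\mathbf i'\in[n]^m}|\operatorname{per}K[\mathbf i,\mathbf i']|^2=m!\sum_{\pi\in S_m}\ \prod_{\text{cycles }c\text{ of }\pi}\operatorname{tr}(KK^*)^{|c|}\le m!\prod_{t=0}^{m-1}\big(\|K\|_F^2+t\|K\|^2\big).$$
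Here we used $\operatorname{tr}(KK^*)^l\le\|K\|_F^2\|K\|^{2l-2}$ and the generating function for permutations by number of cycles. The right side is at most $m!\Lambda^m$. Thus the sum over $\mathbf i$ of the modulus of (10) is at most $\Lambda^{j/2}\prod_\alpha\sqrt{m_\alpha!}$.

**Summing over patterns.** At most $\prod_\alpha s_\alpha^{m_\alpha}/(m_\alpha!)^2$ patterns have the sizes $(m_\alpha)$. Using $\sum t^{3/2}\le(\sum t)^{3/2}$ for nonnegative terms, the multinomial theorem and (9), we obtain
$$j!\,d_j\le\Lambda^{j/2}\sum_{\sum m_\alpha=j}\prod_\alpha\frac{s_\alpha^{m_\alpha}}{(m_\alpha!)^{3/2}}\le\Lambda^{j/2}\Big\{\frac{(7j^{4/3})^j}{j!}\Big\}^{3/2}.$$
Since $j!\ge(j/e)^j$, $7^3e^5<250^2$ and $\|K\|\le1/500$,
$$d_j\le\Big(\frac{250^2\Lambda}j\Big)^{j/2}\le2^{-j}\Big(1+\frac{250000\|K\|_F^2}j\Big)^{j/2}\le2^{-j}e^{125000\|K\|_F^2}.$$
Substituting in (8) proves the lemma. ∎

### D Properties of the integrand

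We prove Proposition 3 in four steps.

**The coefficients of $\Phi$.** We first show that there is $N_0=e^{O(1+D)}$ such that
$$|\Phi(\cdot\,;a,b)|_\rho\le N_0e^{\tau\|a\|\|b\|}\qquad\text{for all }a,b\in\mathbb C^n.\tag{11}$$
Consider the power series
$$\Delta=\det(I-WE)^{-1},\qquad Z=b^T(I-WE)^{-1}Wa,\qquad Z_0=\sum_ia_ib_iw_i,\qquad Z_1=Z-Z_0.$$
Then $\Phi=\Delta e^{Z_1}$. Suppose first that $a$ and $b$ are unit vectors. The rank-one determinant formula gives
$$\det\{I-W(E+\lambda ab^T)\}^{-1}=\sum_{q\ge0}\lambda^q\Delta Z^q.$$
For $|\lambda|=\eta$, the matrix $K=R(E+\lambda ab^T)$ has norm at most $2R\eta=1/500$. By Lemma 2 and (3), the left side has $|\cdot|_R$ norm at most some $N_0=e^{O(1+D)}$. Cauchy's formula in $\lambda$, applied to each coefficient, gives $|\Delta Z^q|_R\le N_0(1000R)^q$.

As $|Z_0|_R\le R$, the binomial theorem gives $|\Delta Z_1^q|_R\le N_0(1001R)^q$. Every monomial of $\Delta Z_1^q$ has degree at least $2q$. Hence
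$$|\Delta Z_1^q|_\rho\le(\rho/R)^{2q}N_0(1001R)^q=N_0\tau^q.$$
For general $a,b$, this bound is multiplied by $(\|a\|\|b\|)^q$. Dividing by $q!$ and summing proves (11).

Since $\rho\eta<1/2$, the function $\Phi$ is holomorphic near the polydisc $|w_i|\le\rho$ and equals its series there. Also, $l^{l-1}/l!\le e^{l-1}$, so the functions of $u_i$ in (4) satisfy
$$\|v_i\|_{\mathcal A}\le\frac1{397},\qquad\|w_i\|_{\mathcal A}\le400e^{1/397}\le\rho,\qquad\|\chi_i-1\|_{\mathcal A}\le\frac1{396}\le\tau.\tag{12}$$
By submultiplicativity, the right side of (11) also bounds the $\mathcal A$ norm of $\Phi$ as a function of $u$.

**The integral.** As $z$ goes once around its circle, $v=ze^{-v}$ winds once around zero. We have $w=1/v$ and $dz/z=(1+v)\,dv/v$. The residue theorem gives
$$\int_{\mathbb T}(1+y\chi)w^m=\frac1{2\pi\mathrm i}\oint\frac{1+v+y}{v^{m+1}}\,dv=\begin{cases}1+y,&m=0,\\1,&m=1,\\0,&m\ge2.\end{cases}$$
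Let $\phi_S$ be the coefficient of $\prod_{i\in S}w_i$ in $\Phi$. Termwise integration, justified by (11), yields
$$\int_{\mathbb T^n}\prod_i(1+a_ib_i\chi_i)\,\Phi=\sum_{S\subseteq[n]}\phi_S\prod_{i\notin S}(1+a_ib_i).\tag{13}$$
The right side is the sum of the square-free coefficients of $e^{Z_0}\Phi=\Delta e^Z$.

Under $\xi_s=\tan(\theta_s/2)$, the integral of (5) over $\theta$ becomes an expectation over $g$ with density $\pi^{-r}e^{-\|g\|^2}$. For an $r\times r$ matrix $Y$ of norm less than one, $\mathbb Ee^{g^*Yg}=\det(I-Y)^{-1}$. We have $Z=g^*Yg$ with $Y=U^*(I-WE)^{-1}WU(B-I)$. For small $w$, it follows that
$$\mathbb E(\Delta e^Z)=\frac1{\det(I-WE)\det(I-Y)}=\frac1{\det\{I-W(A-I)\}}.$$
The expectation converges absolutely and uniformly on a small polydisc, so it commutes with taking coefficients. By (2) and (13), $\int f=\operatorname{per}A$.

**The pointwise bound.** For $s,t\ge0$,
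$$|1-s|+\sqrt{st}\le\exp(5s/12+t/3).\tag{14}$$
If $s\le1$, then $\sqrt{st}\le s+t/4$ bounds the left side by $1+t/4$. If $s>1$, then $\sqrt{st}\le s/4+t$ bounds it by $y-1$, where $y=5s/4+t$. In that case $e^{y/3}\ge e^{4/3}(y-1)/3\ge y-1$.

Take $s_i=|(Ug)_i|^2$ and $t_i=|(UBg)_i|^2$. Then $|1+a_ib_i|\le|1-s_i|+\sqrt{s_it_i}$. Since $\|B\|\le1$, we also have $\sum t_i\le\sum s_i=\|\xi\|^2$. By (14), there are $c_i\ge0$ with
$$|1+a_ib_i|\le e^{c_i},\qquad\sum_ic_i\le\tfrac34\|\xi\|^2.\tag{15}$$
If $|v_i|\le1/200$, then $|w_i|\le\rho$ and $|\chi_i-1|\le\tau$. We use (11), (15), the bound $\|a\|\|b\|\le2\|\xi\|^2$, and $e^c+y\le e^{c+y}$ for $c,y\ge0$. They give
$$|f|\le N_0\pi^r\prod_s(1+\xi_s^2)\,\exp\{(-1+\tfrac34+4\tau)\|\xi\|^2\}\le e^{O(1+D)}e^{-\|\xi\|^2/10}.$$
This also shows that $f$ is continuous where some $\theta_s=\pi$.

**The Fourier coefficients.** Write
$$H(u,\xi)=\exp\Big(-\sum_s\xi_s^2\Big)\prod_i(1+a_ib_i\chi_i)\,\Phi.$$
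Extend the real-linear maps $\xi\mapsto a$ and $\xi\mapsto b$ complex-linearly to $\mathbb C^{2r}$. Each Fourier coefficient $H_k(\xi)$ of $H$ in $u$ is then entire.

Let $\xi$ be real, let $\max_s|\zeta_s|\le1$, and let $a',b'$ be the values at $\xi+\zeta$. We have $\|a'-a\|\le4\sqrt r$ and $\|b'-b\|\le2\sqrt r$. Hence
$$\sum_i|a'_ib'_i-a_ib_i|\le8\sqrt r\|\xi\|+8r,\qquad\|a'\|\|b'\|\le2(\|\xi\|+2\sqrt r)^2.$$
By (12) and (15),
$$\|1+a'_ib'_i\chi_i\|_{\mathcal A}\le\exp\big(c_i+|a'_ib'_i-a_ib_i|+\tau|a'_ib'_i|\big).$$
Together with (11), this gives
$$\sum_k|H_k(\xi+\zeta)|\le N_0\exp\{-0.21\|\xi\|^2+O(\sqrt r\|\xi\|+r)\}\le e^{O(1+D)}e^{-\|\xi\|^2/10}.$$
Cauchy's formula in $\zeta$ now shows, for every multi-index $\beta$, that
$$\sum_k|\partial^\beta H_k(\xi)|\le\beta!\,e^{O(1+D)}e^{-\|\xi\|^2/10}.\tag{16}$$

Put $f_k(\theta)=\pi^r\prod_s(1+\xi_s^2)H_k(\xi)$. Since $\partial_{\theta_s}=\frac12(1+\xi_s^2)\partial_{\xi_s}$, (16) shows that $f_k$ is smooth on $\mathbb T^{2r}$. There are three fixed polynomials $p_0,p_1,p_2$ such that
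$$\prod_s(1-\partial_{\theta_s}^2)f_k=\pi^r\sum_{\beta\in\{0,1,2\}^{2r}}\prod_sp_{\beta_s}(\xi_s)\,\partial^\beta H_k.$$
By (16) and $r=O(D)$, the sum over $k$ of the modulus of this expression is at most $e^{O(1+D)}$, uniformly in $\theta$. The operator on the left multiplies the Fourier coefficient at $l\in\mathbb Z^{2r}$ by $\prod_s(1+l_s^2)$. Therefore
$$\|f\|_{\mathcal A}\le e^{O(1+D)}\Big(\sum_{l\in\mathbb Z}\frac1{1+l^2}\Big)^{2r}=e^{O(1+D)}.\qquad∎$$

### E Cost of evaluating the integrand

We prove Proposition 4. Take $T=\lceil100N/\varepsilon\rceil$. It suffices to evaluate each value of $f$ with mean absolute error at most $\varepsilon/10$. The weights in (6) are nonnegative and sum to one, so the total mean absolute error is then at most $0.11\varepsilon$. Markov's inequality and at most two applications of Lemma 5 give a total failure probability of at most $0.13$.

Let $L$ be an integer equal to a sufficiently large constant multiple of $1+D+\log(1/\varepsilon)$, rounded up. Truncate each series $v_i$ after $L$ terms. This changes $v_i$ by at most $2^{-L}$ and keeps $|v_i|\le1/397$. For fixed $z$ and $\xi$, expression (5) is holomorphic in $v$ and bounded by $N$ on the polydisc $|v_i|\le1/200$. Cauchy's estimate along a complex line shows that the truncation changes $f$ by $O(N2^{-L})\le\varepsilon/100$. From now on, $f$ denotes the truncated version.

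**(i)** If $2^n\le1/\varepsilon$, the formula of Ryser (1963) gives the exact answer in $O(n^2/\varepsilon)$ operations. Otherwise $L=O(n)$, and Gaussian elimination evaluates (5) in $O(n^3)$ operations. There are $2T-1$ evaluations, which gives the stated cost.

**(ii)** If $\|\xi\|^2>10L$, return zero, with error at most $Ne^{-L}$. Otherwise, write $f=f_0e^\Psi$. The factor $f_0$ can be computed in $O(n^2+nL)$ operations, and
$$\Psi=\sum_{l\ge1}\Big\{\frac1l\operatorname{tr}(WE)^l+b^T(WE)^lWa\Big\}.$$
Given an estimate $\tilde\Psi$, let $\tilde f$ be the nearest point to $f_0e^{\tilde\Psi}$ in the disc of radius $N$ about zero. Then
$$|\tilde f-f|\le N\min\{2,|e^{\tilde\Psi-\Psi}-1|\}\le2N|\tilde\Psi-\Psi|.$$
It therefore suffices to estimate $\Psi$ with mean absolute error at most $\varepsilon/(40N)$.

We have $\|WE\|\le1/2$, $\|WE\|_F^2=O(D)$ and $\|a\|\|b\|\le20L$. The terms with $l>L$ thus contribute $O((D+L)2^{-L})\le\varepsilon/(80N)$. The terms $b^T(WE)^lWa$ with $l\le L$ take $O(n^2L)$ operations in total.

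For the traces, we compute a low-rank contribution exactly and sample the remainder, as in Meyer et al. (2021). Apply Lemma 5 once to $E$, with $m$ chosen below, and put $E'=(I-VV^*)E$. Then $\|E'\|\le\eta$ and, with probability at least $0.99$, $\|E'\|_4^4\le400D^2/m$. Telescoping gives
$$\operatorname{tr}(WE)^l-\operatorname{tr}(WE')^l=\sum_{s=0}^{l-1}\operatorname{tr}\{V^*E(WE')^{l-1-s}(WE)^sWV\}.$$
All these differences, for $l\le L$, can be computed in $O(n^2mL^3)$ operations. The traces of $WE'$ and $(WE')^2$ take $O(n^2)$ operations.

For $3\le l\le L$, average $x^*(WE')^lx$ over $m$ independent vectors $x$ distributed as in Section 3.1 (Hutchinson, 1989). The average is unbiased for the trace and has variance at most $\|(WE')^l\|_F^2/m$. Hölder's inequality for Schatten norms gives
$$\|(WE')^l\|_F\le2^{3-l}\rho^3\|E'\|_4^3.$$
Summed over $l$, the mean absolute error is $O(D^{3/2}m^{-5/4})$. This is at most $\varepsilon/(80N)$ for a suitable $m=e^{O(1+D)}\varepsilon^{-4/5}$.

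Including step 1, the total cost is
$$O\big(n^2(1+D)^7+Tn^2mL^3\big)\le n^2e^{O(1+D)}\varepsilon^{-9/5}\log^3(1/\varepsilon)\le n^2e^{O(1+D)}\varepsilon^{-1.9}.\qquad∎$$
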